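# Equidistribution of Weierstrass points on non-Archimedean curves in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amini proved a non-Archimedean analogue of the Mumford–Neeman theorem in residue characteristic zero and expected it to hold in every characteristic. We prove it over all fields of characteristic zero, in particular for $p$-adic curves, with an error term of optimal order. In characteristic $p$ the statement can fail, and we determine exactly the curves on which it holds for all sequences of line bundles.

## 1. Introduction

Let $K$ be an algebraically closed field, complete for a nontrivial non-Archimedean valuation $v=-\log|\cdot|$. Let $X/K$ be a smooth connected projective curve of genus $g\ge1$, with Jacobian $J$, theta divisor $\Theta$ and Berkovich space $X^{\rm an}$. Zhang's measure [Zh] is the probability measure
$$\mu=\frac1g\Big(\sum_\xi g_\xi\,\delta_\xi+\sum_e\frac{dx|_e}{\ell_e+\rho_e}\Big)$$
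on a skeleton of $X^{\rm an}$. Here $g_\xi$ is the genus of the vertex $\xi$, $\ell_e$ is the length of the edge $e$, and $\rho_e$ is the effective resistance between its ends after it is removed.

For a line bundle $L$ of degree $d\ge 2g-1$, put $N=h^0(L)=d-g+1$. We call $L$ *classical* if the Wronskian of a basis of $H^0(L)$, formed with Hasse derivatives of orders $0,\dots,N-1$, is nonzero. This always holds in characteristic zero. The divisor of the Wronskian is then the *Weierstrass divisor* $W(L)$, of degree $gN^2$. For nonclassical $L$ one uses the generic order sequence instead, but that definition will play no role. Put $\mu_L=\delta_{W(L)}/\deg W(L)$.

### Previous results

Over $\mathbf C$, Mumford and Neeman [Ne] proved that Weierstrass points equidistribute for the Arakelov measure. De Jong [dJ] noted that the analogue at the finite places of a number field was unproved.

Amini [Am] proved that $\mu_{L^n}\to\mu$ for $\deg L>0$ when the **residue field has characteristic zero**. He wrote: "We expect indeed that the equidistribution theorem remains valid in any characteristic."

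Richman [Ri] proved a version for generic divisors on metric graphs, with error $O(1/d)$. Amini, Gierczak and Richman [AGR] compared tropical and algebraic Weierstrass weights in arbitrary residue characteristic. Together these give equidistribution on the skeleton for tropically generic line bundles on totally degenerate curves. I know of no general result in positive residue characteristic.

### New results

A *model function* is a continuous function on some skeleton, affine on its edges, composed with the retraction. Model functions are dense in $C(X^{\rm an})$. Put
$$Q(z)=\prod_{c=-(g-1)}^{g-1}(z+c).$$

**Theorem A.** *Suppose $\operatorname{char}K=0$, with arbitrary residue characteristic. For every model function $\chi$ there is $C=C(X,\chi)$ such that every line bundle $L$ of degree at least $2g-1$ satisfies*
$$\Big|\int\chi\,d\mu_L-\int\chi\,d\mu\Big|\le C\,\frac{1+v(Q(N))}{N^2}.$$
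*In particular, $\mu_{L_n}\to\mu$ weakly whenever $\deg L_n\to\infty$.*

In residue characteristic zero the error is $O(N^{-2})$, which strengthens Amini's theorem. In mixed characteristic it is $O(N^{-2}\log N)$, and this order is attained (§3).

In characteristic $p$, an abelian variety is *supersingular* if it is isogenous to a power, possibly the zeroth, of a supersingular elliptic curve. Let $P\subset J$ be the smallest abelian subvariety with $J/P$ supersingular. It is the sum of the non-supersingular simple abelian subvarieties of $J$.

**Theorem B.** *Suppose $\operatorname{char}K=p>0$. The following are equivalent.*

1. *$\mu_{L_n}\to\mu$ weakly for every sequence with $\deg L_n\to\infty$.*
2. *$\Theta$ contains no translate of $P$.*

*If they hold, all line bundles of sufficiently large degree are classical. If they fail, there is a counterexample consisting of classical line bundles. If $J$ is supersingular, these can be taken to be powers of $\mathcal O(x_0)$, for any $x_0\in X(K)$.*

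Thus equidistribution holds whenever $J$ has no supersingular isogeny factor, for example for ordinary curves and Mumford curves. For $g\le2$ it fails exactly when $J$ is supersingular. The failure in genus one is elementary, since a supersingular elliptic curve has only one $p^n$-torsion point. When (2) fails and $J$ is not supersingular, we do not claim a counterexample among the powers of a single bundle.

### Method

We start from the idea of Ônishi's paper [Ô]. The Frobenius–Stickelberger determinant of a Riemann–Roch basis is a theta function times a product of differences. Letting the points collide gives Kiepert's formula, which expresses a Wronskian of growing size as one fixed theta function evaluated at $Nx$.

In characteristic zero we follow the leading Schur polynomial through this collision and treat $N$ as an algebraic variable. Schur expansions of theta functions go back to Sato and Segal–Wilson [SW]; see also [NY].

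In characteristic $p$ we use a jet argument in the tradition of Bloch–Ochiai, Buium and Pillay–Ziegler [PZ]. It shows that a failure of equidistribution makes $N$ a short sum of Frobenius maps on a quotient of $J$. Similar sums occur in [MS].

## 2. Reduction to an estimate on the Jacobian

Put $F=K(X)$. Fix $x_0\in X(K)$ and let $\iota(x)=[x-x_0]$. We identify $\operatorname{Pic}^{g-1}$ with $J$ using a theta characteristic, so that $\Theta=\{M:h^0(M)>0\}$ is symmetric. We regard a morphism $X\to A$ also as a point of $A(F)$.

### The determinant identity

Let $s_1,\dots,s_N$ be a basis of $H^0(L)$. As $D$ ranges over effective divisors of degree $N$, the complex $H^0(L)\to H^0(L|_D)$ computes the cohomology of $L(-D)$, because $H^1(L)=0$. Its determinant therefore cuts out the pullback of $\Theta$.

Near a point of the small diagonal of $X^N$, trivialize $L$, choose a local coordinate $t$, and put $t_l=t(x_l)$. Use the basis $1,\ t-t_1,\ (t-t_1)(t-t_2),\dots$ of $H^0(L|_D)$. For a local equation $\theta$ of $\Theta$, we obtain the Frobenius–Stickelberger identity
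$$\theta\big(L(-x_1-\dots-x_N)\big)=\text{unit}\cdot\frac{\det\big(s_i(t_l)\big)}{\prod_{l<l'}(t_l-t_{l'})}.\tag{1}$$
On the small diagonal the quotient becomes the Wronskian, up to sign. Define
$$\varphi_L:X\to J,\qquad \varphi_L(x)=L(-Nx)=\varphi_L(x_0)-N\iota(x).$$
Then $L$ is classical if and only if $\varphi_L(X)\not\subset\Theta$, and in that case $W(L)=\varphi_L^*\Theta$.

### Potentials

Give $\mathcal O(\Theta)$ a canonical metric and put $\lambda=-\log\|1_\Theta\|:J^{\rm an}\to\mathbf R\cup\{+\infty\}$. We use two standard facts.

**(W)** The function $\lambda$ is bounded below. There are a constant $C$ and finitely many affine opens $V\subset J$, each with an equation $\theta_V$ of $\Theta$ and fixed generators of $\mathcal O(V)$, with the following property. Every point of $J^{\rm an}$ lies in some $V^{\rm an}$ such that, at this point, the generators have absolute value at most $1$ and $\lambda\le v(\theta_V)+C$.

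This follows from continuity of the metric and compactness of $J^{\rm an}$.

**(Z)** The pullback of this metrized bundle by $x\mapsto a-N\iota(x)$ has curvature measure $gN^2\mu$, for every $a\in J(K)$.

See [Zh, He]. For general $K$ this is read off from the description of canonical metrics by Raynaud uniformization [GS] and the compatibility of $\iota$ with the tropical Abel–Jacobi map [BR]. The abelian part gives the vertex terms of $\mu$, and the quadratic form on the tropical Jacobian gives the edge terms.

Put $u_L=\lambda\circ\varphi_L$. If $L$ is classical, the Poincaré–Lelong formula [Th] gives
$$dd^cu_L=gN^2\mu-\delta_{W(L)}.$$
For a model function $\chi$, the measure $dd^c\chi=\sum a_\xi\delta_\xi$ is supported on finitely many points of type 2. Hence
$$\int\chi\,d\mu-\int\chi\,d\mu_L=\frac1{gN^2}\sum_\xi a_\xi\,u_L(\xi).\tag{2}$$
Since $u_L$ is bounded below uniformly in $L$, it suffices to bound $u_L(\xi)$ from above for each fixed $\xi$ of type 2.

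### Passing to a disc

Choose a component of $X^{\rm an}\setminus\{\xi\}$ that is an open disc disjoint from the support of $\mu$. Choose $t\in F$ identifying a small closed subdisc with the closed unit disc. Let $\eta$ be the Gauss point of this subdisc and $v_\eta$ its valuation on $F$. The function $u_L$ is superharmonic on the open disc, so
$$u_L(\xi)\le u_L(\eta).\tag{3}$$

Let $Th=\sum_i(D^{(i)}h)s^i$ be the Taylor homomorphism $F\to F[[s]]$, where the $D^{(i)}$ are the Hasse derivatives with respect to $t$. Then
$$v_\eta(D^{(i)}h)\ge v_\eta(h)\qquad(h\in F,\ i\ge0).\tag{4}$$
This is clear on the Tate algebra $K\langle t\rangle$. It passes to quotients because it says that $Th/h$ has integral coefficients and constant term $1$.

The point $\eta$ is fixed in §§3–5.

## 3. Proof of Theorem A

Assume $\operatorname{char}K=0$. Let $U\subset X$ be a nonempty affine open on which $t$ is regular and étale. For $x\in U$, let $x+s$ denote the formal point near $x$ with coordinate $t(x)+s$. Put $\gamma_x(s)=\iota(x+s)-\iota(x)$, a point of the formal group of $J$.

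Multiplication by an indeterminate $z$ is defined in this formal group by $z\gamma=\exp(z\log\gamma)$. For a chart $V$ as in (W), write
$$\theta_V\big(b-z\gamma_x(s)\big)=\sum_{i\ge0}c_i(b,x,z)s^i,\qquad c_i\in\mathcal O(V\times U\times\mathbf A^1).$$

**Lemma 1.** *Every common zero of $c_0,\dots,c_{g^2}$ satisfies $Q(z)=0$.*

*Proof.* Fix $b\in V(K)$, regarded as a class of degree $g-1$, and fix $x\in U(K)$. Let $n_1>n_2>\cdots$ be the integers $n$ with
$$h^0(b-nx)>h^0(b-(n+1)x).$$
By Riemann–Roch, no $n\ge g$ occurs, every $n<-g$ occurs, and exactly $g$ values occur in $[-g,g-1]$. Hence $\nu_i=n_i+i$ defines a partition $\nu$ contained in the $g\times g$ square.

For $N\ge g$, the vanishing orders at $x$ of sections of $b+Nx$ are $N-i+\nu_i$, for $1\le i\le N$. Apply (1) to a basis with these orders. The lowest homogeneous term of
$$\theta_V\big(b-\gamma_x(t_1)-\dots-\gamma_x(t_N)\big)$$
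is then $\kappa_NS_\nu(t_1,\dots,t_N)$, where $S_\nu$ is the Schur polynomial and $\kappa_N\ne0$. Setting the last variable equal to zero shows that $\kappa_N=\kappa$ is independent of $N\ge g$.

Now set all the variables equal to $s$. The hook-content formula [Mac, I.3, Ex. 4] gives
$$c_{|\nu|}(b,x,N)=\kappa\prod_{(i,j)\in\nu}\frac{N+j-i}{\operatorname{hook}(i,j)}\qquad(N\ge g).$$
Both sides are polynomials in $N$, so the identity holds with $z$ in place of $N$. Since $|\nu|\le g^2$ and $|j-i|\le g-1$, the lemma follows. ∎

By the Nullstellensatz, on each chart there are $r\ge1$ and regular functions $h_i$ with
$$Q(z)^r=\sum_{i=0}^{g^2}h_i(b,x,z)\,c_i(b,x,z).\tag{5}$$
There are finitely many charts, so one $r$ serves for all.

Given $L$, choose the chart that (W) provides for $\varphi_L(\eta)$. Evaluate (5) at the $F$-point for which $b=\varphi_L$, $x$ is the generic point and $z=N$. At this point
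$$c_i=D^{(i)}(\theta_V\circ\varphi_L).$$
With respect to $v_\eta$, the coordinates of $b$ and the integer $N$ are integral, while the coordinates of $x$ are fixed. So $v_\eta(h_i)\ge-C$ with $C$ independent of $L$. By (4),
$$r\,v(Q(N))\ge v_\eta(\theta_V\circ\varphi_L)-C.$$
Thus $u_L(\eta)\le r\,v(Q(N))+C'$. Together with (2) and (3), this proves Theorem A. ∎

**Sharpness.** Let $X$ be an elliptic curve in mixed characteristic, and take $L=\mathcal O(N\cdot0)$ with $N=p^n$. Multiplication by $N$ preserves the minimal skeleton, so $u_L(\xi)=O(1)$ for $\xi$ on it. On a small disc about $0$, the formal logarithm gives $u_L(\eta)=v(N)+O(1)$. For $\chi$ with $dd^c\chi=\delta_\eta-\delta_\xi$, the error (2) therefore has exact order $N^{-2}\log N$.

**Corollary.** *Let $X$ be defined over a finite extension $K_0$ of $\mathbf Q_p$. Of the $gN^2$ points of $W(L)$, counted with multiplicity, only $O(1+\log N)$ lie in $X(K_0)$, uniformly in $L$.*

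*Proof.* The compact set $X(K_0)$ is covered by finitely many closed discs disjoint from the skeleton. Apply Theorem A to a nonnegative model function that vanishes on the skeleton and is at least $1$ on these discs. ∎

## 4. Tools in characteristic $p$

From now on $\operatorname{char}K=p$. For a power $q$ of $p$, write $\mathrm{Fr}_q:Y\to Y^{(q)}$ for the relative Frobenius. It identifies the function field of $X^{(q)}$ with $F^q\subset F$.

We use Chow's rigidity theorem freely: abelian subvarieties and homomorphisms of abelian varieties do not change under an extension of algebraically closed fields.

### Turning approximate incidence into exact incidence

Fix a nonprincipal ultrafilter on $\mathbf N$ and positive reals $R_j\to\infty$. Assertions about $j$ are meant for almost all $j$, and limits, $O(\cdot)$ and $o(\cdot)$ are taken along the ultrafilter. In particular, a sequence with finitely many values may be treated as constant.

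Let $K^*\subset F^*$ be the ultrapowers of $K\subset F$. For $h=(h_j)\in F^*$ put
$$w(h)=\lim v_\eta(h_j)/R_j\in[-\infty,+\infty].$$
Then $\mathcal O=\{w\ge0\}$ is a valuation ring containing $F$, with maximal ideal $\{w>0\}$. Let $\Omega$ be its residue field, and let $k\subset\Omega$ be the residue field of $\mathcal O\cap K^*$. The field $k$ is algebraically closed and contains $K$.

Let $A/K$ be an abelian variety. A sequence of morphisms $f_j:X\to A$ defines a point of $A(F^*)=A(\mathcal O)$, and hence a *reduction* $y\in A(\Omega)$. Reduction is additive. The *locus* of $(f_j)$ is the Zariski closure of $y$ in $A_k$, an irreducible subvariety.

Given powers $q_j$ of $p$, define a field embedding
$$\sigma:F\to F^*,\qquad \sigma(h)=(h^{q_j})_j.$$
It maps $\overline{\mathbf F}_p$ onto itself. Let $K_1$ be the algebraic closure of the compositum $K\sigma(K)$ in $K^*$, and put $E_1=K_1\sigma(F)$.

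**Lemma 2.**

(a) *If $q_j\to\infty$, then $K$ and $\sigma(K)$ are linearly disjoint over $\overline{\mathbf F}_p$.*

(b) *If $q_j=o(R_j)$, then the field $E_1$ is contained in $\mathcal O$, and so embeds in $\Omega$. The residue of $\sigma(t)$ is transcendental over $k$.*

*Proof.* Suppose first that $q_j\to\infty$. Every finite-dimensional $\overline{\mathbf F}_p$-subspace of $K$ has a basis $(c_i)$ adapted to the valuation filtration. This means that the basis elements of any given valuation, after division by one of them, have linearly independent residues over $\overline{\mathbf F}_p$. We claim that, for fixed $a_i\in K$ not all zero,
$$\sum a_ic_i^q\ne0\quad\text{and}\quad \Big|v\Big(\sum a_ic_i^q\Big)\Big|=O(q)\tag{6}$$
for all large powers $q$ of $p$.

For large $q$, the terms of least valuation form a fixed set $I$, on which $v(a_i)$ and $v(c_i)$ are both constant. Divide by one of these terms and reduce. The result is $\sum_{i\in I}\tilde a_i\tilde c_i^{\,q}$, with nonzero $\tilde a_i$ and independent $\tilde c_i$. It suffices to show that this sum is nonzero for large $q$.

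Let $\Lambda$ be the field generated by these residues over $\overline{\mathbf F}_p$. Write $\tilde a_i=\sum_l m_{il}\omega_l$, where $m_{il}\in\overline{\mathbf F}_p$ and the $\omega_l\in\Lambda$ are independent over $\overline{\mathbf F}_p$. Our sum equals
$$\sum_l\omega_l\Big(\sum_i m_{il}^{1/q}\tilde c_i\Big)^q,$$
and some inner sum is nonzero. It remains to see that the $\omega_l$ are independent over $\Lambda^q$ for large $q$. The $\Lambda$-spans of their spaces of relations over $\Lambda^q$ decrease, so they stabilize. The reduced echelon basis of the stable span consists of relations over $\bigcap_q\Lambda^q=\overline{\mathbf F}_p$, and so it is empty. This proves (6), and (a) follows.

Assume now that $q_j=o(R_j)$. If $q_j\to\infty$, then (6) shows that $w$ vanishes on the nonzero elements of the ring generated by $K$ and $\sigma(K)$. If $q_j$ is bounded, that ring is $K$. In both cases $K\sigma(K)\subset\mathcal O$. Since $\mathcal O$ is integrally closed, $K_1\subset\mathcal O$.

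The definition of the Gauss valuation gives
$$w\Big(\sum a_i\sigma(t)^i\Big)=\min_i w(a_i)\qquad(a_i\in K^*).$$
This proves the transcendence assertion and shows that $K_1(\sigma(t))\subset\mathcal O$. The field $E_1$ is algebraic over $K_1(\sigma(t))$, so it also lies in $\mathcal O$. ∎

### A lemma on jets

**Lemma 3.** *Let $A$ be an abelian variety and $C$ a smooth connected projective curve over an algebraically closed field $k$. Let $E=k(C)$, let $x\in C(E)$ be the generic point, and let $\Omega'\supset E$ be a field.*

*Let $T:\Omega'\to\Omega'[[s]]$ be a $k$-algebra homomorphism congruent to the identity modulo $s$. Assume that $T(E)\subset E[[s]]$ and that $(x,Tx)$, viewed over $E((s))$, is generic in $C\times C$.*

*Let $y\in A(\Omega')$ have Zariski closure $Y\subset A$ with finite stabilizer. Suppose that $\gamma=Ty-y$ is nonzero and lies in $A(E[[s]])$. Then there are $m\ge1$, a morphism $y_0:C\to A$ and a closed subset $Z\subsetneq Y$ such that $my-y_0(x)\in mZ$.*

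*Proof.* Let $\mathcal Z\subset C\times A$ be the reduced closure of $(x,y)$. It is integral and flat over $C$, so its fibres define a morphism $h:C\to\operatorname{Hilb}(A)$. The fibre $\mathcal Z_x$ is the schematic closure of $y$ in $A_E$.

Applying $T$ to $(x,y)\in\mathcal Z$ gives $y+\gamma\in\mathcal Z_{Tx}$. Schematic closure commutes with the flat base change $E\to E[s]/(s^n)$, and $\gamma$ is defined over $E[[s]]$. Hence
$$\mathcal Z_x+\gamma\subset\mathcal Z_{Tx}\pmod{s^n}.$$
Both sides are flat over $E[s]/(s^n)$ and agree modulo $s$, so they are equal. As $n$ is arbitrary,
$$h(Tx)=h(x)+\gamma.\tag{7}$$

Consider the pairs of points of $C$ whose fibres are translates of each other. They form a closed subset of $C\times C$, because $A$ is proper. By (7) this subset contains the generic point. So all fibres are translates of a single closed fibre $Z$.

Let $S$ be the scheme-theoretic stabilizer of $Z$. Since $Y$ is a union of translates of $Z$, it is stable under $S(k)$. Hence $S$ is finite. The orbit of $Z$ is a closed subscheme $A/S$ of the Hilbert scheme. Since $C$ is reduced, $h$ factors through a morphism $z:C\to A/S$. Writing $\rho:A\to A/S$ for the projection, we have
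$$z(Tx)-z(x)=\rho(\gamma),\qquad \rho(y)-z(x)\in\rho(Z).$$

Suppose $Z=Y$ as sets. Then $\mathcal Z=C\times Y$, so $z$ is constant and $\gamma\in S(E[[s]])=S(k)$. Since $\gamma\equiv0\pmod s$, this gives $\gamma=0$, a contradiction. Thus $Z\subsetneq Y$.

Finally, choose an isogeny $\rho':A/S\to A$ with $\rho'\rho=[m]$ for some $m\ge1$, and put $y_0=\rho'z$. ∎

## 5. Proof of (2)⇒(1) in Theorem B

Measure the degree of a morphism $X\to A$ by a fixed symmetric very ample bundle on $A$. Degree is a nonnegative quadratic form on $A(F)$. It is positive definite on the lattice $A(F)/A(K)=\operatorname{Hom}(J,A)$.

Call a sequence $e_j:X\to A$ *elementary* if there are powers $q_j$ of $p$ with
$$e_j\in A(F^{q_j}),\qquad \deg e_j=O(q_j).$$
Equivalently, $e_j$ is $\mathrm{Fr}_{q_j}$ followed by a map of bounded degree. Call $(f_j)$ *sparse* if, for some fixed $m\ge1$, the sequence $(mf_j)$ is a finite sum of elementary sequences. Both properties are preserved by composition with a fixed homomorphism.

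**Proposition 4.** *Let $f_j:X\to A$ satisfy $\deg f_j=O(R_j)$, and let $Y$ be its locus. There is an abelian subvariety $H\subset A$ such that $Y$ contains a translate of $H_k$ and the image of $(f_j)$ in $A/H$ is sparse.*

*Proof.* We use induction on $\dim Y$, for all $A$ at once. We will use the following observation: if $mY$ contains a translate of an abelian subvariety, or is stable under it, then the same is true of $Y$. Indeed, $[m]^{-1}(mY)$ is a finite union of translates of $Y$.

If $Y$ is stable under a nonzero abelian subvariety, we pass to the quotient and apply the induction hypothesis. So assume that $Y$ has finite stabilizer.

If the maps $f_j$ are constant, take $H=0$. Otherwise let $q_j$ be the inseparable degree of $f_j$, which is the largest power of $p$ with $f_j\in A(F^{q_j})$. If $\lim q_j/R_j>0$, then $(f_j)$ is elementary and we again take $H=0$. We may therefore assume $q_j=o(R_j)$ and use Lemma 2(b).

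*Step 1: the Taylor map at scale $q_j$.* Define $K$-algebra homomorphisms
$$T_j:F^{q_j}\to F^{q_j}[[s]],\qquad T_j(h^{q_j})=\sum_i(D^{(i)}h)^{q_j}s^i.$$
Let $F'\subset F^*$ be the ultraproduct of the fields $F^{q_j}$, and let $\Omega'\subset\Omega$ be the residue field of $\mathcal O\cap F'$. The reduction $y$ of $(f_j)$ lies in $A(\Omega')$. By (4), the $T_j$ induce, coefficient by coefficient, a $k$-algebra homomorphism $T':\Omega'\to\Omega'[[s]]$.

Put $C_1=X\otimes_{K,\sigma}K_1$ and $C=C_1\otimes_{K_1}k$. By Lemma 2(b), $E_1$ is the function field of $C_1$, and the compositum $E=kE_1\subset\Omega'$ is the function field of $C$. We have
$$T'(\sigma h)=\sum_i\sigma(D^{(i)}h)s^i,\qquad T'(\sigma t)=\sigma t+s.$$
Thus $T'(E)\subset E[[s]]$, and $(x,T'x)$ is generic in $C\times C$, where $x$ is the generic point of $C$.

*Step 2: the jets are defined over $E$.* By the Dieudonné–Manin theorem [Ma], the formal group $\hat J$ is isogenous to a formal group $G$ of finite height defined over $\mathbf F_p$. Choose $\alpha:\hat J\to G$ and $\beta:G\to\hat J$ with $\beta\alpha=[p^c]$. Write
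$$f_j=a_j+\psi_j\circ\mathrm{Fr}_{q_j}\circ\iota,\qquad a_j\in A(K),\quad \psi_j\in\operatorname{Hom}(J^{(q_j)},A).$$
Since $G^{(q_j)}=G$, the map $\Phi_j=\hat\psi_j\circ\beta^{(q_j)}$ lies in $\operatorname{Hom}(G,\hat A)$. Put $\Gamma=\alpha(T\iota-\iota)$, a fixed tuple of series in $sF[[s]]$. Then
$$T_j(p^cf_j)-p^cf_j=\Phi_j\big(\Gamma^{(q_j)}\big),\tag{8}$$
where $\Gamma^{(q_j)}$ is obtained by raising the coefficients of $\Gamma$ to the power $q_j$.

The $\mathbf Z_p$-module $\operatorname{Hom}(G,\hat A)$ is finitely generated, and its elements divisible by $p^n$ have no terms of degree below $p^n$. So each coefficient of $\Phi_j$ takes finitely many values and may be treated as constant. It follows that each coefficient of (8), viewed in $F^*$, lies in $K\sigma(F)\subset E_1$. Hence
$$\gamma:=T'(p^cy)-p^cy\in A(E[[s]]).$$

*Step 3: the jets are nonzero.* Choose $n$ with $p^n>\deg[p^c]_A$. The inseparable degree of $p^cf_j$ is less than $p^nq_j$. An element of $F^{q_j}$ whose image under $T_j$ is constant modulo $s^{p^n}$ lies in $F^{p^nq_j}$. Therefore (8) is nonzero modulo $s^{p^n}$. One of its coefficients thus defines a nonzero element of $E_1$. Since $E_1$ embeds in $\Omega'$, we get $\gamma\ne0$.

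*Step 4: lowering the dimension.* Apply Lemma 3 to $p^cy$, whose closure $p^cY$ has finite stabilizer. We obtain $m\ge1$, $y_0:C\to A_k$ and $Z\subsetneq p^cY$ with
$$mp^cy-y_0(x)\in mZ.$$
By rigidity, $y_0$ is a translate of a morphism $e:C_1\to A_{K_1}$. The point $e\in A(E_1)\subset A(F')$ is represented by a sequence $e_j\in A(F^{q_j})$.

After clearing denominators, the projective coordinates of $e$ are $K^*$-linear combinations of finitely many elements $\sigma(h_l)$, with $h_l\in F$. So those of $e_j$ are $K$-linear combinations of the $h_l^{q_j}$. Hence $\deg e_j=O(q_j)$, and $(e_j)$ is elementary.

The maps $f'_j=mp^cf_j-e_j$ have degree $O(R_j)$. Their locus $Y'$ lies in a translate of $mZ$, so $\dim Y'<\dim Y$. By induction, $Y'$ contains a translate of some $H_k$ such that $(f'_j)$ is sparse modulo $H$. Then $(f_j)$ is sparse modulo $H$. Moreover $mp^cY$ contains a translate of $H_k$, and therefore so does $Y$. ∎

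**Proposition 5.** *Let $\pi:J\to B$ be a surjective homomorphism, let $a_j\in J(K)$, and let $N_j\to\infty$ be integers. If $\big(\pi\circ(a_j-N_j\iota)\big)$ is sparse, then $B$ is supersingular.*

*Proof.* We may assume that $B$ is simple and nonzero, and we may change it by an isogeny. Passing to the induced homomorphisms, we have
$$mN_j\pi=\sum_{i=1}^r\psi_{ij}\circ\mathrm{Fr}_{q_{ij}},\tag{9}$$
where each $\psi_{ij}:J^{(q_{ij})}\to B$ is nonzero and has bounded degree on $X^{(q_{ij})}$. For fixed $q$ there are only finitely many such homomorphisms. Since $N_j\to\infty$, we must have $q_{ij}\to\infty$ for some $i$. Let $\sigma$ be the embedding attached to this sequence.

*Step 1: descent to a finite field.* Embed $X$ in a projective space, and let $\mathcal H/\mathbf F_p$ be the corresponding Hilbert scheme of smooth connected curves. The curves admitting a nonconstant map to $B$ of degree at most $D$ form a constructible set $\Sigma\subset\mathcal H_K$. For suitable $D$ it contains the points $[X^{(q_{ij})}]$, so $\sigma([X])\in\Sigma(K^*)$.

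By Lemma 2(a), the Zariski closure of $\sigma([X])$ over $K$ is defined over $\overline{\mathbf F}_p$. The set $\Sigma$ contains a dense open subset of this closure, and hence an $\overline{\mathbf F}_p$-point. So $B$ is a quotient of a Jacobian defined over $\overline{\mathbf F}_p$. By rigidity we may assume, after an isogeny, that $B$ and its very ample bundle are defined over a finite field $\mathbf F_{q_0}$. Let $\varpi\in\operatorname{End}(B)$ be the Frobenius endomorphism.

*Step 2: an exponential equation.* Write $q_{ij}=q_0^{n_{ij}}r_i$, where $r_i<q_0$ is a power of $p$ independent of $j$. Since $K$ is perfect, $\psi_{ij}$ is the $q_0^{n_{ij}}$-twist of a homomorphism $J^{(r_i)}\to B$ of the same bounded degree. We may take this homomorphism to be a fixed $\psi_i'$. Then (9) becomes
$$mN_j\pi=\sum_i\varpi^{n_{ij}}\circ\psi_i'\circ\mathrm{Fr}_{r_i}.$$

Compose on the right with a section of $\pi$ up to isogeny. Since $B$ is simple, $\mathbf Q(\varpi)$ is a field, and we can apply a left $\mathbf Q(\varpi)$-linear projection $\operatorname{End}(B)\otimes\mathbf Q\to\mathbf Q(\varpi)$. We obtain
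$$N_j=\sum_i c_i\varpi^{n_{ij}},\qquad c_i\in\mathbf Q(\varpi).$$
Merge terms whose exponents have bounded difference, and discard zero terms. Then $|n_{ij}-n_{i'j}|\to\infty$ for $i\ne i'$. Some exponent, say $n_{1j}$, tends to infinity.

Embed $\mathbf Q(\varpi)$ in $\mathbf C$. By Weil's theorem $|\varpi|=\sqrt{q_0}$. Since $N_j$ is real,
$$\sum_ic_i\varpi^{n_{ij}}-\sum_i\bar c_i\bar\varpi^{\,n_{ij}}=0.\tag{10}$$

*Step 3: the unit equation.* We use the theorem of Evertse and van der Poorten–Schlickewei [Ev]. It states that a homogeneous linear equation with fixed nonzero coefficients in a number field has, up to scaling, only finitely many solutions in $S$-units for which no proper nonempty subsum vanishes.

Partition (10) into minimal vanishing subsums. We may take the partition to be independent of $j$. The term $c_1\varpi^{n_{1j}}$ shares a subsum with another term, and their ratio takes finitely many values. Comparing absolute values shows that the other term is $-\bar c_1\bar\varpi^{\,n_{1j}}$.

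Hence $\varpi/\bar\varpi=\varpi^2/q_0$ is a root of unity. By Tate's isogeny theorem, $B$ is supersingular. ∎

**End of the proof.** Assume condition (2) of Theorem B. We claim that
$$\sup_{\deg L=d}u_L(\eta)/N^2\longrightarrow0\qquad(d\to\infty)\tag{11}$$
as an ordinary limit. If not, there are $\varepsilon>0$ and line bundles $L_j$ with $N_j\to\infty$ and $u_{L_j}(\eta)\ge\varepsilon N_j^2$. The value $+\infty$ is allowed here.

Take $R_j=N_j^2$ and $f_j=\varphi_{L_j}$, so that $\deg f_j=O(R_j)$. We may use a single chart $V$ from (W). The coordinates of $(f_j)$ then lie in $\mathcal O$, and $(\theta_V\circ f_j)$ lies in its maximal ideal. So the locus of $(f_j)$ is contained in $\Theta_k$.

By Proposition 4, $\Theta_k$ contains a translate of some $H_k$ such that $(f_j)$ is sparse modulo $H$. By Proposition 5, $J/H$ is supersingular, so $P\subset H$. The closed set $\{b:b+P\subset\Theta\}$ is defined over $K$ and has a $k$-point. It therefore has a $K$-point, contrary to our assumption. This proves (11).

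For large $d$, (11) shows that $u_L(\eta)$ is finite, so $L$ is classical. Equations (2) and (3) then give convergence on model functions, and weak convergence follows by density. ∎

## 6. Proof of (1)⇒(2) in Theorem B

Suppose that $b+P\subset\Theta$. We construct classical line bundles whose Weierstrass divisors put a fixed proportion of their mass at $x_0$.

The closed sets
$$\Sigma_M=\{z\in J:\ b-mz\in\Theta\text{ for }1\le m\le M\}$$
decrease, so they stabilize at some $M=M_0$. For any geometric point $z$ of $\Sigma_{M_0}$, the closure of $\{mz:m\ge1\}$ is a proper algebraic subgroup. Thus a nonzero multiple of $z$ lies in a proper abelian subvariety, which is defined over $K$ by rigidity.

Since $\iota(X)$ generates $J$, the generic point of $p^n\iota(X)$ does not lie in $\Sigma_{M_0}$. For each $n$ we can therefore choose $1\le m_n\le M_0$ such that, with $N_n=m_np^n$,
$$b-N_n\iota(X)\not\subset\Theta.$$
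Let $L_n$ be the line bundle of class $b+N_nx_0$. Then $\varphi_{L_n}=b-N_n\iota$. For large $n$ the bundle $L_n$ is classical, and $W(L_n)=\varphi_{L_n}^*\Theta$.

Let $\pi:J\to B=J/P$ be the projection, which is smooth. Choose isogenies $B\to E_0^r\to B$, with $E_0$ a supersingular elliptic curve, whose composite is $[m'p^c]$ with $p\nmid m'$. The map $[p]$ on $E_0$ is purely inseparable of degree $p^2$, and $[m']$ is étale. Hence, for $n\ge c$, the pullbacks under $N_n\pi\iota$ of local parameters at $0\in B$ vanish at $x_0$ to order at least $p^{2(n-c)}$.

A local equation of $\Theta$ at $b$ lies in the ideal of $b+P=\pi^{-1}(\pi(b))$. This ideal is generated by the pullbacks of local parameters at $\pi(b)$. So $W(L_n)$ has multiplicity at least $p^{2(n-c)}$ at $x_0$, and
$$\mu_{L_n}(\{x_0\})\ge\frac1{gM_0^2p^{2c}}.$$
Since $x_0$ is outside the support of $\mu$, the measures $\mu_{L_n}$ do not converge to $\mu$.

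If $J$ is supersingular, then $P=0$ and we may take $b=(g-1)x_0$. In that case every $L_n$ is a power of $\mathcal O(x_0)$. This completes the proof of Theorem B. ∎
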